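# The local–global conjecture for zero-cycles on general products of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming finiteness of Tate–Shafarevich groups, we prove Conjecture (E) of Colliot-Thélène, Sansuc, Kato and Saito for products of curves that have zero-cycles of degree one and satisfy explicit genericity conditions. We also prove it for the associated Kummer surfaces. Over $\mathbb Q$, the genericity conditions hold for 100% of products of elliptic curves. The proof treats all primes, including 2.

## 1. Introduction

Let $X$ be a smooth projective variety over a number field $k$. Put $CH_{0,\mathbb A}(X)=\prod_v CH_0(X_{k_v})$, where the archimedean factors are taken modulo norms from $\bar k_v$. Write $\widehat M=\varprojlim M/n$. Conjecture (E), as formulated by van Hamel and Wittenberg [W, §1], asserts that
$$\widehat{CH_0(X)}\longrightarrow\widehat{CH_{0,\mathbb A}(X)}\longrightarrow \operatorname{Hom}(\operatorname{Br}X,\mathbb Q/\mathbb Z)$$
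is exact. It is the conjunction, over all primes $p$, of the statements $(E_p)$ obtained by using $p$-adic completions.

### Previous results

Saito and Colliot-Thélène proved (E) for curves whose Jacobian has finite Tate–Shafarevich group Ш; see [W, Remarques 1.1]. Harpaz and Wittenberg [HW] proved that (E) passes from the fibres to the total space in fibrations over such curves with rationally connected generic fibre.

For surfaces of positive geometric genus, the known results are partial.

* For products of elliptic curves, Gazaki–Hiranouchi [GH] show that certain local terms vanish. Gazaki–Koutsianas [GK] and Wills [Wi] obtain approximation results at particular primes for certain self-products of CM curves. See [GL] for Kummer surfaces.
* Assuming finiteness of Ш, there are existence theorems for rational points on certain Kummer varieties [SSD, HS], and for zero-cycles of degree one on certain surfaces $y^2=f_1(x_1)f_2(x_2)$ [CSS]. They do not approximate local Chow classes.
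* Ieronymou's results for K3 surfaces [I] assume Skorobogatov's conjecture on rational points.
* Over global function fields, Scavia and Suzuki [SS] prove a cohomological analogue of $(E_p)$ for almost all $p$, assuming the Tate conjecture and liftability. They also give an unconditional example, and note that no such result is known over number fields.

To my knowledge, (E) was not known for any surface with $p_g>0$, even assuming finiteness of Ш.

### New results

For a principally polarised abelian variety $A/k$, consider two conditions.

* **(F)** Ш$(A/L)$ is finite for every finite extension $L/k$.
* **(V)** There are a finite extension $F/k$ and a quadratic extension $K/F$ such that $A(K)$ has odd rank.

Given (F), condition (V) holds if $\dim A$ is odd and $k$ has a real place. It also holds if, at some place $v\nmid2$, the reduction is semistable of toric rank one with component group of odd order (Lemma 2.1).

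For Jacobians $J_1,\dots,J_r$ and a prime $p$, consider also:

* **(I$_p$)** The Galois modules $J_i[p]$ are absolutely irreducible and pairwise non-isomorphic.

All curves are smooth, projective and geometrically connected.

**Theorem A.** *Let $C_1,\dots,C_r$ be curves over $k$, each with a zero-cycle of degree one. Suppose that their Jacobians satisfy (F), (V) and (I$_p$). Then $(E_p)$ holds for $X=C_1\times\dots\times C_r$. Moreover, if $T$ denotes the Albanese kernel, then*
$$T(X)\longrightarrow\prod_v T(X_{k_v})/p$$
*is surjective. In particular, if (I$_p$) holds for every $p$, then $X$ satisfies (E).*

**Theorem B.** *Let $f_1,f_2\in k[x]$ be separable of odd degrees at least 3. Suppose that the Jacobians of the curves $y^2=f_i(x)$ satisfy (F), (V) and (I$_p$). Then $(E_p)$ holds for every smooth projective model of $y^2=f_1(x_1)f_2(x_2)$.*

When both degrees are 3, this is the Kummer K3 surface of a product of elliptic curves.

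**Corollary C.**

1. *In Theorems A and B, if (I$_p$) is replaced by $\operatorname{End}_k(\prod J_i)=\mathbb Z^r$, then $(E_p)$ holds for all but finitely many $p$.*
2. *Assume (F) for elliptic curves over $\mathbb Q$. Then (E) holds for the product of 100% of $r$-tuples of elliptic curves over $\mathbb Q$, ordered by height, and for the Kummer surface of 100% of pairs. An explicit pair is $y^2+y=x^3-x$, $\ y^2+y=x^3+x^2$.*

These results are conditional on (F). Some hypothesis of this kind is unavoidable: (E) for $X$ implies (E) for each $C_i$, and for a curve with a rational point this forces Ш to have no nonzero divisible element [W, §1]. Nothing is proved here at primes where (I$_p$) fails. In particular, self-products are not covered.

### The method

Condition (I$_p$) is related to the work of Skorobogatov and Zarhin [SZ]. They show that the mixed Brauer classes on a product are cup products of torsors on the factors, indexed by Galois homomorphisms $J_2[n]\to J_1[n]$. They evaluate these classes by using Poitou–Tate duality to globalise the local torsor classes on each factor separately.

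Our construction of cycles has a similar globalisation step. Under (I$_p$) there is no nonzero Galois homomorphism $J_2[p]\to J_1[p]$. The Kummer classes of local points $a$ and $b$ can therefore be globalised independently, to classes $\alpha$ and $\beta$. We arrange that $\alpha$ and $\beta$ generate the Selmer groups of suitable twists, so that they come from points. Explicit norms of products of these points then approximate $a\times b$.

Producing points from small Selmer groups is Swinnerton-Dyer's method, and we vary Selmer groups in the manner of Mazur–Rubin [MR2]. Lemma 3.3 adapts a density argument of Khare–Larsen–Ramakrishna [KLR]. The sum $m(P)$ in §4 is Kolyvagin's derivative. The description of $T$ by symbols follows Raskind–Spiess [RS].

## 2. Results used

Write $\Gamma_F$ for the absolute Galois group of $F$, and $M^*$ for the Cartier dual of $M$. Condition (F) for $A$ implies finiteness of Ш for all isogeny factors of Weil restrictions of base changes of $A$. This covers every twist used below, and we state the parity results accordingly in terms of Mordell–Weil ranks.

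**(R1) Poitou–Tate duality** [Mi, I.4.10]. Let $M$ be a finite $\mathbb F_p[\Gamma_F]$-module, unramified outside a finite set $S$ containing the places above $p\infty$. For a finite set $\mathcal Q$ of primes outside $S$, let $H(M,\mathcal Q)\subset H^1(F,M)$ be the finite group of classes unramified outside $S\cup\mathcal Q$. Put
$$H(M)=H(M,\emptyset),\qquad H_S(M)=\bigoplus_{v\in S}H^1(F_v,M).$$
An element of $H_S(M)\oplus\bigoplus_{q\in\mathcal Q}H^1(F_q,M)/H^1_{\rm ur}$ comes from $H(M,\mathcal Q)$ if and only if it is orthogonal to $H(M^*)$ under the sum of the local Tate pairings.

**(R2) Quadratic parity** (Morgan [Mo, §1 and Theorem 10.20]). To a principally polarised $A$ over a local field $E$ of characteristic zero, and a quadratic character $\eta$ of $\Gamma_E$, is attached an invariant $\kappa(A,\eta)\in\mathbb Z/2$. It vanishes if $\eta$ is trivial, or if $A$ has good reduction and the residue characteristic is odd. If $K/F$ is a quadratic extension of number fields with character $\eta$, then under (F)
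$$\operatorname{rk}A(K)\equiv\sum_v\kappa(A_{F_v},\eta_v)\pmod 2.$$
If $\Gamma_E$ preserves a quadratic refinement of the Weil pairing on $A[2]$, then $\psi(g)=\dim A[2]^g \bmod 2$ is a character, and
$$\kappa(A,\eta)=\dim_{\mathbb F_2} A(E)/N A(E_\eta)+(\eta,\psi).\tag{2.1}$$
Here $E_\eta$ is the extension cut out by $\eta$, and $(\eta,\psi)\in\mathbb Z/2$ is the Hilbert symbol.

**(R3) Dihedral parity** (Mazur–Rubin [MR1, Theorem A, Lemma 5.1, Corollary 5.3]; for abelian varieties see the end of their introduction). Let $A/F$ be principally polarised and satisfy (F). Let $L/F$ be dihedral of degree $2\ell$, with $\ell$ an odd prime and with quadratic subfield $K$. Suppose that the places above $\ell$ and the places of bad reduction split in $L/K$. Suppose also that $L/K$ ramifies only at primes split in $K/F$. Then the multiplicity of a nontrivial character of $\operatorname{Gal}(L/K)$ in $A(L)\otimes\mathbb C$ is congruent to $\operatorname{rk}A(K)$ modulo 2.

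**(R4) Quadratic maps** (Poonen–Rains [PR, §4]). For a principally polarised $A/F$ there are quadratic maps $h_v:H^1(F_v,A[2])\to\mathbb Q/\mathbb Z$ whose associated bilinear forms are the Tate pairings. They vanish on the Kummer images, and $\sum_v h_v$ vanishes on global classes. They are unchanged by quadratic twisting [Mo].

**(R5) The Cassels–Tate pairing** (Tate, Flach; see [PS]). Suppose that $A/F$ has finite Ш and a polarisation of degree prime to $p$. If $p=2$, suppose that the polarisation comes from a line bundle defined over $F$. Then Ш$(A/F)[p]$ has even dimension.

**Lemma 2.1.** *Assume (F). Then (V) holds if and only if $\kappa(A_E,\eta)=1$ for some finite extension $E$ of a completion of $k$ and some $\eta$. This is so in the two cases listed in §1.*

*Proof.* Necessity follows from (R2). For sufficiency, choose $F/k$ with a completion equal to $E$. Then choose $K/F$ with local character $\eta$ at that place, and split at all other places that divide $2\infty$ or are bad for $A$.

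Every symplectic automorphism $g$ of $A[2]$ fixes a quadratic refinement. Indeed, for any refinement $h$, the function $h\circ g-h$ is linear and vanishes on $\ker(g-1)$. It therefore equals $l\circ(g-1)$ for a linear form $l$, and $h-l$ is fixed. So (2.1) applies whenever the Galois image on $A[2]$ is cyclic.

For $E=\mathbb R$ and $\eta\ne1$, it gives
$$\kappa\equiv\dim\pi_0A(\mathbb R)+\dim A(\mathbb R)[2]\equiv\dim A.$$

In the semistable case, inertia acts on $A[2]$ through a nontrivial transvection. Choose an unramified $E/k_v$ over which this transvection generates the whole image, and let $\eta$ be the nontrivial unramified quadratic character. Then $\psi$ is ramified, so $(\eta,\psi)=1$. The norm is surjective because the component group has odd order [Ma, Propositions 4.2 and 4.3]. ∎

## 3. Prescribing Selmer groups

This section is unconditional.

### 3.1. Setting

Fix a prime $p$, a number field $F$, and a one-dimensional $\mathbb F_p$-representation $D$ of $\Gamma_F$. Let $\mathcal W$ be a finite nonempty set of modules $W=A_W[p]$, where each $A_W/F$ is an abelian variety with a polarisation of degree prime to $p$. If $p=2$, assume that this polarisation is induced by an embedding in a principally polarised abelian variety.

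Let $\Omega$ be the splitting field of $D$ and all the $W$. It contains $\mu_p$. Assume:

$(*)$ *The $W\in\mathcal W$ are absolutely irreducible and pairwise non-isomorphic, and $H^1(\operatorname{Gal}(\Omega/F),W)=0$.*

The Tate pairing on $H^1(F_v,W)$ is symmetric. It is the bilinear form associated with a quadratic map $h_v$, namely $\frac12\langle\gamma,\gamma\rangle_v$ for odd $p$, and the pullback of the map in (R4) for $p=2$.

Let $S$ be a finite set containing the places above $p\infty$, the bad places of the $A_W$, and the places ramified in $\Omega$. By $(*)$ and Chebotarev's theorem, each nonzero class in $H(W)$ is nonzero at some prime. We enlarge $S$ so that every map $\operatorname{loc}_S:H(W)\to H_S(W)$ is injective.

Let $\mathcal L_W\subset H_S(W)$ be the sum of the Kummer images. It is its own orthogonal complement. Its inverse image $\operatorname{Sel}(W)\subset H(W)$ is the $p$-Selmer group of $A_W$.

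Let $\mathcal P$ be the set of primes $q$ of $\Omega$, not above $S$ and of degree one over $F$, at which all classes in $H(D)$ and $H(D^*)$ vanish. We also write $q$ for the prime of $F$ below. All finite subsets of $\mathcal P$ that we consider lie over distinct primes of $F$.

By (R1), for each $q\in\mathcal P$ we can choose
$$\chi_q\in H(D,\{q\}),\qquad\psi_q\in H(D^*,\{q\}),$$
both ramified at $q$ and trivial on $S$. If $D\simeq D^*$, take $\psi_q=\chi_q$.

Call $\mathcal Q\subset\mathcal P$ *unlinked* if $\chi_q$ is trivial at $r$ for all distinct $q,r\in\mathcal Q$. In that case $\chi_{\mathcal Q}=\sum_{q\in\mathcal Q}\chi_q$ agrees locally with $\chi_q$ at each $q\in\mathcal Q$. Reciprocity for $\chi_r\cup\psi_q$ shows that
$$\psi_q\text{ is trivial at }r\ \Longrightarrow\ \chi_r\text{ is trivial at }q.\tag{3.1}$$

For $q\in\mathcal P$ we have $H^1(F_q,W)=\operatorname{Hom}(\Gamma_{F_q},W)$, of dimension $2\dim W$. Define a subspace $\mathcal T_q$ as follows.

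* If $p$ is odd, $\mathcal T_q=\chi_q\otimes W$.
* If $p=2$, $\mathcal T_q$ is the Kummer image of the quadratic twist of $A_W$ by $\chi_q$.

In both cases $h_q$ vanishes on $\mathcal T_q$, and
$$H^1(F_q,W)=H^1_{\rm ur}\oplus\mathcal T_q.$$
For odd $p$ this is clear. For $p=2$ the vanishing is (R4). Some inertia element acts by $-1$ on the 2-primary torsion of the twist. Hence the rational 2-primary torsion is $W$, and the Kummer class of $x\in W$ takes the value $x$ on that element. This gives the decomposition.

Let $f_q\gamma\in W$ be the value at Frobenius of the unramified component of $\gamma$. Put $W^\vee=\operatorname{Hom}(W,\mathbb F_p)$, and let $\partial_q\gamma\in W^\vee$ be the functional obtained by pairing $\gamma$ with $H^1_{\rm ur}\simeq W$. Then
$$h_q(\gamma)=\partial_q\gamma\cdot f_q\gamma,\qquad
\langle\gamma,\gamma'\rangle_q=\partial_q\gamma\cdot f_q\gamma'+\partial_q\gamma'\cdot f_q\gamma.$$
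Reciprocity therefore gives
$$\sum_{q\in\mathcal Q}\partial_q\gamma\cdot f_q\gamma=0\quad\text{if }\gamma\in H(W,\mathcal Q)\text{ and }\operatorname{loc}_S\gamma\in\mathcal L_W.\tag{3.2}$$

Finally, put
$$\operatorname{Sel}_{\mathcal Q}(W)=\{\gamma\in H(W,\mathcal Q):\operatorname{loc}_S\gamma\in\mathcal L_W,\ f_q\gamma=0\text{ for all }q\in\mathcal Q\}.$$
Call $W$ *odd* or *even* according to the parity of $\dim\operatorname{Sel}(W)$.

**Proposition 3.1.** *For each odd $W$, let $a_W\in\mathcal L_W$ be given. There are disjoint nonempty finite sets $\mathcal Q_W\subset\mathcal P$, for $W\in\mathcal W$, with unlinked union, and nonzero classes $\alpha_W$ with $\operatorname{loc}_S\alpha_W=a_W$ for odd $W$, with the following property. Whenever $\mathcal Q$ is a union of some of these sets and contains $\mathcal Q_W$,*
$$\operatorname{Sel}_{\mathcal Q}(W)=\begin{cases}\mathbb F_p\alpha_W& W\text{ odd},\\0&W\text{ even}.\end{cases}$$

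### 3.2. Choosing primes

The *type* of $q\in\mathcal P$ is the tuple of maps $f_q:H(W)\to W$. Call $q$ *$W$-neutral* if the $W$-component of its type is zero, and *neutral* if its type is zero.

By (R1) and the injectivity of $\operatorname{loc}_S$, the map $\partial_q$ has a linear section $\gamma_q:W^\vee\to H(W,\{q\})$. Fix one. If $q$ is $W$-neutral, (R1) allows us to require $\operatorname{loc}_S\gamma_q=0$, and we do so. Define bilinear forms on $W^\vee$ by
$$b^W_{qr}(x,y)=y\cdot f_r(\gamma_qx).$$
By (3.2), $b^W_{qq}$ is alternating if $q$ is $W$-neutral. Reciprocity for $\gamma_qx\cup\gamma_ry$ gives
$$b^W_{qr}(x,y)=-b^W_{rq}(y,x)\quad\text{if }q\ne r\text{ and one of them is }W\text{-neutral}.\tag{3.3}$$

For $r\neq q$ define the *symbol*
$$s_q(r)=\big((b^W_{qr})_W,\ \chi_q(\mathrm{Frob}_r),\ \psi_q(\mathrm{Frob}_r)\big)\in\Xi.$$
Here $\Xi=\prod_W\operatorname{Bil}(W^\vee)\times D\times D^*$, and the last entry is omitted if $D\simeq D^*$.

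**Lemma 3.2.** *Fix $q_1,\dots,q_n\in\mathcal P$. As $r$ varies in $\mathcal P$, its type and the symbols $s_{q_1}(r),\dots,s_{q_n}(r)$ are jointly equidistributed in $\prod_W\operatorname{Hom}(H(W),W)\times\Xi^n$.*

*Proof.* Let $M$ run through $\mathcal W\cup\{D,D^*\}$, up to isomorphism. Let $\bar H_M$ be the image of $H(M,\{q_1,\dots,q_n\})$ in $\operatorname{Hom}(\Gamma_\Omega,M)$. The evaluation map
$$\Gamma_\Omega\longrightarrow\prod_M\operatorname{Hom}(\bar H_M,M)$$
is surjective. Otherwise its image, a proper submodule of a semisimple Galois module, would be killed by a nonzero equivariant map to some $M$. By $(*)$ and Schur's lemma, that map is evaluation at a nonzero element of $\bar H_M$. Such an element cannot vanish on $\Gamma_\Omega$.

The classes killed by restriction to $\Omega$ lie in $H(M)$, and are zero if $M\in\mathcal W$. The classes $\chi_{q_i}$, $\psi_{q_i}$ and $\gamma_{q_i}x$, with $x$ running through a basis of $W^\vee$, are independent modulo the respective groups $H(M)$, by their ramification. Now apply Chebotarev's theorem over $\Omega$. ∎

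This lemma does not control the forms $b^W_{rr}$. We deal with them by a density argument. Taking a limit of counting measures along a nonprincipal ultrafilter gives a finitely additive probability measure $\mu$ on all subsets of the set of neutral primes, extending relative natural density. Choose a set $\mathcal C$ of neutral primes, with $\mu(\mathcal C)>0$, on which $(b^W_{rr})_W$ has a constant value $(\beta_W)_W$.

Call a finite set $\mathcal Q$ *flexible* if, for every $(\xi_q)\in\Xi^{\mathcal Q}$,
$$\mu\{r\in\mathcal C:s_q(r)=\xi_q\text{ for all }q\in\mathcal Q\}>0.$$
The empty set is flexible.

**Lemma 3.3.** *If $\mathcal Q$ is flexible, then so is $\mathcal Q\cup\{q\}$ for all but finitely many $q\in\mathcal P$.*

*Proof.* Let $\mathcal C'$ be one of the finitely many sets in the definition. Suppose that $q_1,\dots,q_n$ and $\xi_1,\dots,\xi_n$ satisfy $\mu(\mathcal C'\cap s_{q_i}^{-1}(\xi_i))=0$. Let $u_i$ be the indicator function of $s_{q_i}^{-1}(\xi_i)$ minus $1/|\Xi|$.

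By Lemma 3.2 the $u_i$ are orthogonal, so $\int(\sum u_i)^2\,d\mu\le n$. On $\mathcal C'$, outside a null set, $\sum u_i=-n/|\Xi|$. Hence $n\le|\Xi|^2/\mu(\mathcal C')$. ∎

We may thus enlarge a flexible set, keeping it flexible, by adding either

* **(a)** a prime with any prescribed type and any prescribed symbols relative to the earlier primes, or
* **(b)** a prime of $\mathcal C$ with any prescribed symbols relative to the earlier primes.

We always prescribe the $D$- and $D^*$-components of symbols to be zero. By (3.1), the resulting set is unlinked.

### 3.3. Proof of Proposition 3.1

We construct the blocks $\mathcal Q_{W_0}$ one after another. All symbols relative to primes of earlier blocks are prescribed to be zero.

Fix $W_0$. Its block will be $\mathcal Q'\sqcup\mathcal R$. Using (a), choose $\mathcal Q'$ such that:

* its primes are $W$-neutral for every $W\ne W_0$;
* $(f_q)_{q\in\mathcal Q'}$ is injective on $H(W_0)$;
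* it contains a neutral prime $q_0$.

For each $W$ put
$$V=\bigoplus_{q\in\mathcal Q'}W^\vee,\qquad
\mathcal H=\{\gamma\in H(W,\mathcal Q'):\operatorname{loc}_S\gamma\in\mathcal L_W\}.$$
We have maps $\partial:\mathcal H\to V$ and $f:\mathcal H\to V^\vee$. Note that $\dim V$ is even. We write $\gamma_{\mathcal Q'}$ for the sum of the sections $\gamma_q$, and similarly for other sets of primes.

**Step 1.** *Given an alternating form $\theta$ on $V$ for each $W$, we can choose $\mathcal R\subset\mathcal C$ so that, for every $W$,*
$$\operatorname{Sel}_{\mathcal Q'\cup\mathcal R}(W)\simeq\{\gamma\in\mathcal H:f\gamma=\theta(\partial\gamma,\cdot)\}.\tag{3.4}$$
*The isomorphism respects $\operatorname{loc}_S$ and is the identity on classes with $\partial\gamma=0$.*

Take $|\mathcal R|$ even and at least $|\mathcal Q'|$, and put $V'=\bigoplus_{r\in\mathcal R}W^\vee$. The forms $b^W_{rr'}$ assemble to an alternating form $\omega$ on $V'$. The forms $b^W_{qr}$ assemble to a pairing $b:V\times V'\to\mathbb F_p$. The diagonal blocks of $\omega$ equal $\beta_W$. By (b), we may prescribe in advance both $b$ and the blocks of $\omega$ above the diagonal.

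We can prescribe $\omega$ to be nondegenerate. To do so, write $W^\vee=\operatorname{rad}\beta_W\oplus W'$ and group the primes of $\mathcal R$ in pairs. In each pair, let the off-diagonal block pair the two radicals perfectly and vanish on both copies of $W'$. Set all other off-diagonal blocks equal to zero.

Since $\dim V'\ge\dim V$, the symplectic space $V/\operatorname{rad}\theta$ embeds in $(V',\omega)$. So $\theta=t^*\omega$ for a linear map $t:V\to V'$. Prescribe $b(x,y)=\omega(tx,y)$.

A class in $H(W,\mathcal Q'\cup\mathcal R)$ with localisation in $\mathcal L_W$ is uniquely $\gamma+\gamma_{\mathcal R}y$, with $\gamma\in\mathcal H$ and $y\in V'$. By neutrality of $\mathcal R$ and (3.3), the Selmer conditions at $\mathcal R$ and at $\mathcal Q'$ are
$$b(\partial\gamma,\cdot)+\omega(y,\cdot)=0,\qquad f\gamma-b(\cdot,y)=0.$$
The first says $y=-t\partial\gamma$. The second then says $f\gamma=\theta(\partial\gamma,\cdot)$. This proves (3.4).

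**Step 2: the choice of $\theta$ for $W\ne W_0$.** Here $\mathcal H=\operatorname{Sel}(W)\oplus\gamma_{\mathcal Q'}V$, and $f$ kills $\operatorname{Sel}(W)$. By (3.2), $f(\gamma_{\mathcal Q'}x)=\theta_0(x,\cdot)$ for an alternating form $\theta_0$. Choose $\theta$ with $\theta-\theta_0$ nondegenerate. Then (3.4) gives
$$\operatorname{Sel}_{\mathcal Q_{W_0}}(W)=\operatorname{Sel}(W).\tag{3.5}$$

**Step 3: the choice of $\theta$ for $W=W_0$.** Put $V_0=\partial\mathcal H$. The functionals on $H(W)$ given by pairing with $\mathcal L_W$ are exactly those vanishing on $\operatorname{Sel}(W)$. Hence (R1) gives
$$V_0=f(\operatorname{Sel}(W))^\perp.$$
As $f$ is injective on $H(W)$, we get $\dim V_0\equiv\dim\operatorname{Sel}(W)\pmod2$. The formula $\theta_0(\partial\gamma,x)=x\cdot f\gamma$ therefore gives a well-defined form on $V_0$. It is alternating by (3.2).

For any $\theta$, the map $\partial$ identifies the right side of (3.4) with the radical of $\theta|_{V_0}-\theta_0$. It is injective because $f$ is injective on $\operatorname{Sel}(W)$. For surjectivity, suppose $\partial\gamma$ is in the radical. Then $f\gamma-\theta(\partial\gamma,\cdot)$ lies in $V_0^\perp=f(\operatorname{Sel}(W))$, so we can correct $\gamma$ by a Selmer class.

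If $W$ is even, choose $\theta$ so that this radical is zero.

Suppose $W$ is odd. By (R1) and the injectivity of $f$ on $H(W)$, there is $\gamma_0\in\mathcal H$ with $\operatorname{loc}_S\gamma_0=a_W$. Adding a class $\gamma_{q_0}x$ if necessary, we may assume $x_0=\partial\gamma_0\ne0$. Choose $\theta|_{V_0}$ so that the radical is $\mathbb F_px_0$. Then $\theta(x_0,\cdot)=f\gamma_0$ on $V_0$. Extend $\theta$ to an alternating form on $V$ for which this identity holds on all of $V$. The right side of (3.4) is now $\mathbb F_p\gamma_0$. Let $\alpha_W$ be the class corresponding to $\gamma_0$.

**Step 4: unions of blocks.** Fix $W$. Of two primes in different blocks, at least one is $W$-neutral. So our prescription and (3.3) give $b^W_{qr}=b^W_{rq}=0$ for such primes.

Let $\mathcal Q\supset\mathcal Q_W$ be a union of blocks. A class in $H(W,\mathcal Q)$ has the form
$$\gamma+\sum_{W'\ne W}\gamma_{\mathcal Q_{W'}}x_{W'},\qquad\gamma\in H(W,\mathcal Q_W).$$
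Each summand is locally trivial at the primes of the other blocks, and all summands except $\gamma$ are trivial on $S$. The sum therefore lies in $\operatorname{Sel}_{\mathcal Q}(W)$ exactly when each summand lies in the Selmer group of its own block. By (3.5), this forces every $x_{W'}$ to vanish. Thus $\operatorname{Sel}_{\mathcal Q}(W)=\operatorname{Sel}_{\mathcal Q_W}(W)$. ∎

## 4. Approximating one symbol

Let $X=\prod C_i$, and fix zero-cycles $e_i$ of degree one on the $C_i$. For any field $E\supset k$, identify $J_i(E)$ with the degree-zero part of $CH_0(C_{i,E})$. The Albanese kernel $T(X_E)$ is the common kernel of the maps $\mathrm{pr}_{i*}$.

Put $e=e_1\times\dots\times e_r$, and let $\iota_i(x)$ be this product with $e_i$ replaced by $x$. Then
$$\Pi(z)=z-\sum_i\iota_i\mathrm{pr}_{i*}z+(r-1)\deg(z)\,e\tag{4.1}$$
is a projector onto $T$. It commutes with base change and norms.

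Expanding a point as $\prod(e_i+(P_i-e_i))$ shows that $T(X_E)$ is generated by the cycles
$$N_{E'/E}(x_1\times\dots\times x_r).\tag{4.2}$$
Here $E'/E$ is finite, each $x_i$ either equals $e_i$ or lies in $J_i(E')$, and at least two are of the second kind.

**Proposition 4.1.** *Let $Y=C_1\times C_2$, and suppose that the Jacobians $A,B$ satisfy (F) and (I$_p$). Let $w,w_1,w_2$ be distinct places of $k$. Suppose there are quadratic characters $\eta_j$ of $k_{w_j}$ with $\kappa(A,\eta_1)=\kappa(B,\eta_2)=1$.*

*Let $a\in A(k_w)$ and $b\in B(k_w)$, and let $\Sigma\ni w$ be a finite set of places. Then there is $z\in T(Y)$ whose image in $T(Y_{k_v})/p$ is $a\times b$ for $v=w$, and is zero for all other $v\in\Sigma$.*

*Proof.* Enlarge $\Sigma$ to contain $w_1,w_2$, the places above $6p\infty$, and the bad places. Put $\Omega_0=k(A[p],B[p])$.

Each quadratic extension in Steps 1 and 2 is chosen by weak approximation. We also require it to ramify at a prime that is unramified in the compositum of $\Omega_0$ and the fields already chosen. This makes it linearly disjoint from that compositum.

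**Step 1: ranks.** Choose a quadratic extension $F/k$ split above $\Sigma$. By (R2), $A(F)$ and $B(F)$ have even rank.

The two vectors $(\kappa(A,\eta_j),\kappa(B,\eta_j))$ have the forms $(1,*)$ and $(*,1)$. So one of them, or their sum, equals $(1,1)$. For each index $j$ used, pick one place of $F$ above $w_j$. Choose a quadratic extension $K/F$, with character $\varepsilon$, which is given by $\eta_j$ at these places and splits at all other places above $\Sigma$. By (R2), $A(K)$ and $B(K)$ have odd rank.

Fix a place of $F$ above $w$, and call it $w$ again. It splits in $K$. By taking norms to $k$, it suffices to solve the problem over $F$ at the places above $\Sigma$.

**Step 2: an auxiliary twist.** This step will ensure the vanishing of $H^1$ in $(*)$. We choose an extension $F'/F$ with Galois closure $M$ and put
$$A'=\ker(N:\operatorname{Res}_{F'/F}A\to A),\qquad B'=\ker(N:\operatorname{Res}_{F'/F}B\to B).$$

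*If $p$ is odd,* let $F'=M$ be quadratic and split above $\Sigma$. Then $A'$ and $B'$ are quadratic twists. Apply (R2) to $F'/F$ and $KF'/K$. It shows that $A'$ and $B'$ have even rank over $F$ and odd rank over $K$. Hence $A'^\varepsilon$ and $B'^\varepsilon$ have odd rank over $F$. Put
$$\mathcal W=\{A'[p],\,B'[p],\,A'^\varepsilon[p],\,B'^\varepsilon[p]\},\qquad D=\mathbb F_p(\varepsilon).$$

*If $p=2$,* use (R1), as in the construction of $\chi_q$, to find a class in $H^1(F,\mathbb F_3(\varepsilon))$ with the following properties. It is trivial above $\Sigma$ and at the primes ramified in $K$, and it ramifies at exactly one other prime, which splits in $K$. This class defines an $S_3$-extension $M/F$ containing $K$. Let $F'$ be a cubic subfield. By (R3) with $\ell=3$, the groups $A'(F)$ and $B'(F)$ have odd rank. Also $M\cap F\Omega_0=F$, because $K\not\subset F\Omega_0$. Put
$$\mathcal W=\{A'[2],\,B'[2]\},\qquad D=\mathbb F_2.$$

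In this case we must check the hypothesis of (R5). Geometrically, $A'=\{x_1+x_2+x_3=0\}\subset A^3$. Let $\lambda$ be the polarisation of $A$, and let $\mathcal B$ be the Poincaré bundle. The induced polarisation of $A'$ has odd degree $3^{2\dim A}$, and equals
$$\sum_i x_i^\vee\lambda x_i=-\sum_{i\ne j}x_i^\vee\lambda x_j.$$
It therefore comes from $\bigotimes_{i<j}(x_i,\lambda x_j)^*\mathcal B^{-1}$. The class of this bundle is Galois invariant, so it descends to $F$. The same argument applies to $B'$ and to all quadratic twists of $A'$ and $B'$.

In both cases, (I$_p$) and linear disjointness show that the members of $\mathcal W$ are absolutely irreducible and pairwise non-isomorphic. The normal subgroup $\operatorname{Gal}(\Omega_0KM/\Omega_0K)$ of $\operatorname{Gal}(\Omega_0KM/F)$ has order prime to $p$ and has no nonzero invariants on any $W$. Inflation–restriction now gives $(*)$. By (R5), $\dim\operatorname{Sel}(W)\equiv\operatorname{rk}A_W(F)\pmod2$.

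For a field $E\supset F$, define a bilinear pairing, compatible with extension of $E$, by
$$[\ ,\ ]:A'(E)\times B'(E)\to T(Y_E),\qquad[P,Q]=N_{E\otimes_F F'/E}(P\times Q).$$
The place $w$ splits completely in $F'$. Define $a'\in A'(F_w)$ and $b'\in B'(F_w)$ as follows.

* For odd $p$, take $a'=(a,-a)$ and $b'=(b,-b)$. Then $[a',b']=2\,a\times b$.
* For $p=2$, take $a'=(a,-a,0)$ and $b'=(b,0,-b)$. Then $[a',b']=a\times b$.

Apply Proposition 3.1 with $S$ containing the places above $\Sigma$. There are exactly two odd modules. For these, prescribe the Kummer classes of $a'$ and $b'$ at $w$, and zero at the other places of $S$. For odd $p$, we use one fixed place of $K$ above $w$ to trivialise both $\varepsilon$-twists. Call the resulting global classes $\alpha$ and $\beta$.

**Step 3: the cycle for odd $p$.** Let $\mathcal Q$ be the union of the four blocks, and put $\chi=\chi_{\mathcal Q}$. This class defines a dihedral extension $L/F$ of degree $2p$ containing $K$. All places above $S$ split in $L/K$. Let $\sigma\in\operatorname{Gal}(L/K)$ satisfy $\chi(\sigma)=1$.

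Put $A'_\chi=\ker(\operatorname{Res}_{L/K}A'\to A')$. Its geometric points are the tuples $(P_j)_{j\in\mathbb Z/p}$ with sum zero, and
$$(gP)_j=gP_{j-\chi(g)}\quad(g\in\Gamma_K),\qquad(\sigma P)_j=P_{j+1}.$$
Its $K$-points are the points $P\in A'(L)$ of norm zero, with $P_j=\sigma^jP$. The isogeny $\pi=\sigma-1$ has as its kernel the diagonal copy of $A'[p]$. We compute its Kummer map $\delta$ at each place $u$ of $K$.

*Suppose $u$ lies above $S$.* A solution of $\pi R=P$ has $R_j=R_0+\sum_{i<j}P_i$. The condition $\sum R_j=0$ becomes
$$pR_0=m(P):=\sum_{j=0}^{p-1}jP_j.$$
So $\delta P$ is the usual Kummer class of $m(P)\in A'(K_u)$.

*Suppose $u$ lies above $\mathcal Q$.* For $x\in A'[p]$, the tuple $R_j=jx$ has sum zero and satisfies $\pi R=x$. Hence $\delta x=-\chi\otimes x$. Since $u\nmid p$, we have $|A'_\chi(K_u)/\pi|=|A'_\chi(K_u)[\pi]|=|A'[p]|$. So the image of $\delta$ is $\chi\otimes A'[p]$.

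*At every other place,* $A'_\chi$ has good reduction and the image of $\delta$ is unramified.

These local conditions are stable under $\operatorname{Gal}(K/F)$. Decomposing into eigenspaces gives an injection
$$\delta:A'_\chi(K)/\pi\hookrightarrow\operatorname{Sel}_{\mathcal Q}(A'[p])\oplus\operatorname{Sel}_{\mathcal Q}(A'^\varepsilon[p])=\mathbb F_p\alpha.$$
By (R3), the finitely generated $\mathbb Z[\zeta_p]$-module $A'_\chi(K)$ has positive rank, so the source is nonzero. Thus $\alpha=\delta P$ for some $P\in A'_\chi(K)$. Likewise $\beta=\delta Q$ for some $Q\in B'_\chi(K)$. Put
$$z_K=\sum_{t=0}^{p-1}t^2\,N_{L/K}[P,\sigma^tQ].$$
At a place $u$ above $S$, the relations $\sum P_i=\sum Q_j=0$ give, modulo $pT(Y_{K_u})$,
$$(z_K)_u\equiv\sum_{i,j}(j-i)^2[P_i,Q_j]=-2\,[m(P),m(Q)].$$

This vanishes modulo $p$ unless $u\mid w$. At the two places above $w$, the pair $(m(P),m(Q))$ is congruent to $(a',b')$ and to $(-a',-b')$, because $\alpha$ and $\beta$ are both anti-invariant. So $N_{K/F}z_K$ is congruent to $-8\,a\times b$ at $w$, and to zero at the other places of $S$. Multiply by an inverse of $-8$ modulo $p$.

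**Step 4: the cycle for $p=2$.** A single quadratic twist would only give twice the required cycle, so we use a biquadratic extension.

Let $\chi_1,\chi_2$ be the quadratic characters of the blocks of $A'[2]$ and $B'[2]$, written multiplicatively. Put $\chi_3=\chi_1\chi_2$. These characters define a biquadratic extension $L/F$ in which $S$ splits completely. By Proposition 3.1, the 2-Selmer groups satisfy
$$\operatorname{Sel}_2(A'^{\chi_1})=\operatorname{Sel}_2(A'^{\chi_3})=\langle\alpha\rangle,\qquad
\operatorname{Sel}_2(B'^{\chi_2})=\operatorname{Sel}_2(B'^{\chi_3})=\langle\beta\rangle.$$
By (R5), these four twists have trivial Ш$[2]$. So $\alpha$ is the Kummer class of points $P_i\in A'^{\chi_i}(F)$ for $i=1,3$, and $\beta$ is the Kummer class of points $Q_i\in B'^{\chi_i}(F)$ for $i=2,3$.

Fix cocycles $\alpha_g,\beta_g$ representing $\alpha,\beta$. We can choose halves $R_i$ of $P_i$ and $S_i$ of $Q_i$ such that
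$$gR_i=\chi_i(g)R_i+\alpha_g,\qquad gS_i=\chi_i(g)S_i+\beta_g.$$
Put $P^\pm=R_3\pm R_1$ and $Q^\pm=S_3\pm S_2$. The cocycles cancel, so these points are defined over $L$. The four conjugates of $(P^+,Q^+)$ are
$$(P^+,Q^+),\quad(P^-,Q^-),\quad(-P^-,-Q^+),\quad(-P^+,-Q^-).$$
Let $z=N_{L/F}[P^+,Q^+]$. Its base change to $L$ is
$$[P^++P^-,\,Q^++Q^-]=[P_3,Q_3].$$
For $v\in S$, the field $L$ embeds in $F_v$, and $P_3,Q_3$ have Kummer classes $\alpha_v,\beta_v$. So $z$ is congruent modulo 2 to $a\times b$ at $w$, and to zero at the other places of $S$. ∎

## 5. Proofs of Theorems A and B

**Lemma 5.1.** *Let $\Omega_0/k$ be finite Galois, and let $Z/k$ be an abelian variety. Let $E_1,\dots,E_n$ be finite extensions of completions of $k$, not necessarily distinct, and let $U_j\subset Z(E_j)$ be nonempty open sets. There are a finite extension $k'/k$ linearly disjoint from $\Omega_0$, distinct places of $k'$ with completions $E_j$, and a point of $Z(k')$ lying in every $U_j$.*

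*Proof.* Group the $E_j$ according to the place $v$ of $k$ below them. Add copies of $k_v$ to obtain étale $k_v$-algebras of one common degree. Approximate their defining polynomials by a polynomial over $k$ that is Eisenstein at a further prime, unramified in $\Omega_0$. By Krasner's lemma, this gives a field $k_0$ with the required completions, linearly disjoint from $\Omega_0$.

If $Z=0$, we are done. Otherwise choose a dense open subset of $Z_{k_0}$ with a finite étale map $h$ to an open subset of an affine space. By Hilbert irreducibility with weak approximation [Ek], there is a $k_0$-point $t$, lying in each open set $h(U_j)$, whose fibre is irreducible over $k_0\Omega_0$. Take $\operatorname{Spec}k'=h^{-1}(t)$. ∎

**Lemma 5.2** (cf. [RS]). *Let $E$ be a nonarchimedean local field of residue characteristic different from $p$. If $J_1,J_2$ have good reduction over $E$, then $a\times b\in pT((C_1\times C_2)_E)$ for all $a\in J_1(E)$ and $b\in J_2(E)$.*

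*Proof.* We have $a=pa'$ over a finite unramified extension $E'$. Also $b=N_{E'/E}b'$ for some $b'$, by [Ma, Corollary 4.4]. The projection formula gives $a\times b=p\,N_{E'/E}(a'\times b')$. ∎

### Proof of Theorem A

By (4.2) and Lemma 5.2, $T(X_{k_v})/p=0$ outside a finite set $\Sigma$. For surjectivity, it therefore suffices to realise one generator (4.2) at one place $v\in\Sigma$, together with zero at the other places of $\Sigma$.

After reordering the factors, write this generator as
$$N_{E/k_v}(a\times b\times x_3\times\dots\times x_r),\qquad a\in J_1(E),\ b\in J_2(E).$$
Lemma 2.1 provides local fields and characters with $\kappa=1$ for $J_1$ and for $J_2$. Apply Lemma 5.1 to these two fields and $E$, with $\Omega_0=k(J_1[p],J_2[p])$ and $Z=\prod_{i\ge3}J_i$.

We obtain a field $k'$ with distinct places $w,w_1,w_2$, where $k'_w=E$, over which the hypotheses of Proposition 4.1 hold. Since $pJ_i(E)$ is open, we also obtain $x'_i\in J_i(k')$ with $x'_i\equiv x_i$ modulo $pJ_i(E)$, whenever $x_i$ has degree zero. For the remaining $i\ge3$, put $x'_i=e_i$.

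Let $z$ be given by Proposition 4.1 for $a$, $b$ and the set of places of $k'$ above $\Sigma$. Then
$$N_{k'/k}(z\times x'_3\times\dots\times x'_r)\in T(X)$$
has the required localisations. This proves surjectivity.

Put $T_{\mathbb A}=\Pi\,CH_{0,\mathbb A}(X)$. It is a quotient of $\prod_vT(X_{k_v})$, so $T(X)\to T_{\mathbb A}/p$ is surjective. A homomorphism that is surjective modulo $p$ is surjective on $p$-adic completions, by successive approximation.

Now let $z$ be an element of the $p$-adic completion of $CH_{0,\mathbb A}(X)$ orthogonal to $\operatorname{Br}X$. We have just shown that $\Pi z$ comes from the completed global group. Each $\mathrm{pr}_{i*}z$ is orthogonal to $\operatorname{Br}C_i$, so it is global by (E) for curves. Hence $\deg z$ is global as well. By (4.1), so is $z$. ∎

### Proof of Theorem B

The statement is birationally invariant [W, Remarques 1.1], so we may choose the model. Let $C_i^d$ be the curve $dy_i^2=f_i(x_i)$, with its rational point $\infty$. Let $X$ be obtained by blowing up the fixed points of the diagonal hyperelliptic involution on $C_1^1\times C_2^1$ and taking the quotient.

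For a field $E\supset k$ and $d\in E^\times$, the same construction applied to $C_1^d\times C_2^d$ gives $X_E$, via $y=dy_1y_2$. Blowing up does not change $CH_0$. We therefore have maps
$$\phi_d:CH_0(C_1^d\times C_2^d)\to CH_0(X_E),$$
compatible with base change and norms.

Let $R$ be a closed Weierstrass point of $C_1^d$. The strict transform of $R\times C_2^d$ maps to $X_E$ through $R\times\mathbb P^1$. Hence
$$\phi_d(R\times b)=0\quad\text{whenever }\deg b=0,\tag{5.1}$$
and the same holds with the factors exchanged. The curve $\infty\times\mathbb P^1\to X$ is defined over $k$ and is independent of $d$. Let $o$ be the class of a $k$-point on it. Then $\phi_d(\infty,\infty)=o$.

By the moving lemma, the degree-zero group $A_0(X_{k_v})$ is generated by the classes $N_{E/k_v}([x]-o)$, where $x=(x_1,x_2,y)$ is an affine $E$-point with $y\ne0$. For any $d$ in the square class of $f_1(x_1)$, the point $x$ lifts to an $E$-point $(P,Q)$ of $C_1^d\times C_2^d$. By (5.1),
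$$[x]-o=\phi_d(a\times b),\qquad a=P-\infty,\quad b=Q-\infty.\tag{5.2}$$

We claim that this class lies in $pA_0(X_E)$ if $v\nmid2p\infty$ is a place of good reduction for both Jacobians. If $E(\sqrt d)/E$ is unramified, this is Lemma 5.2. Otherwise an inertia element acts by $-1$ on $J_1^d[p^\infty]$. Since $a$ is congruent modulo $p$ to a rational $p$-primary torsion point, it is divisible by $p$ when $p$ is odd. When $p=2$, it is congruent to a rational 2-torsion point. As $\deg f_1$ is odd, such a point is represented by a combination of closed Weierstrass points, and (5.1) applies. This proves the claim.

Thus $A_0(X_{k_v})/p=0$ outside a finite set $\Sigma$. Given a generator (5.2) at $v\in\Sigma$, choose $k'$ and $w,w_1,w_2$ as in the proof of Theorem A. Choose $d\in k'^\times$ that lies in the required square class at $w$ and is a square at $w_1$ and $w_2$.

The twists $J_1^d,J_2^d$ over $k'$ satisfy (F) and (I$_p$), and their invariants $\kappa$ at $w_1,w_2$ are unchanged. Let $z$ be the cycle given by Proposition 4.1. Then $N_{k'/k}\phi_d(z)$ is congruent modulo $p$ to the given generator at $v$, and to zero at the other places of $\Sigma$.

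So $A_0(X)\to\prod_vA_0(X_{k_v})/p$ is surjective, and we pass to $p$-adic completions as before. Finally, $CH_0=\mathbb Zo\oplus A_0$. The first summand is handled by (E) for $\operatorname{Spec}k$, which is class field theory. ∎

## 6. Proof of Corollary C

(1) By the theorem of Faltings and Zarhin recalled in [SZ, §3], for almost all $p$ the module $\bigoplus J_i[p]$ is semisimple, with endomorphism ring $\operatorname{End}_k(\prod J_i)/p=\mathbb F_p^r$. This gives (I$_p$).

(2) Condition (V) holds by Lemma 2.1. By Duke [Du], 100% of elliptic curves over $\mathbb Q$ have surjective mod $p$ representation for every $p$.

Let $\Delta_i$ be the discriminant of the $i$-th curve. Suppose that two primes $\ell\ge5$ satisfy $v_\ell(\Delta_i)=1$ and $v_\ell(\Delta_j)=0$. For any $p$, one of them differs from $p$. At that prime $J_i[p]$ is ramified and $J_j[p]$ is not, so these modules are not isomorphic.

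The condition at $\ell$ is a congruence condition of density $\ell^{-1}+O(\ell^{-2})$, and any finitely many of these conditions are independent. Since $\sum1/\ell$ diverges, two such primes exist for 100% of pairs. Hence (I$_p$) holds for all $p$ for 100% of $r$-tuples.

The two explicit curves have discriminants $37$ and $-43$. Their mod $p$ representations are surjective for every $p$ [Se, §5.5]. Ramification at 37 distinguishes them for $p\ne37$, and ramification at 43 does so for $p=37$. ∎

**Remark.** The local groups in Theorem A can be large. Suppose that $\ell\equiv1\pmod p$ and that $C_1,C_2$ become Tate curves over $\mathbb Q_\ell$ whose parameters are $p$-th powers. Each curve then carries a $\mu_p$-torsor inducing $C_i(\mathbb Q_\ell)/p\simeq\mathbb Q_\ell^\times/p$. The cup product of these torsors evaluates on $a\times b$ to the Hilbert symbol, so $T(X_{\mathbb Q_\ell})/p\ne0$. These are open conditions, and they can be imposed at any finite number of primes. Assuming (F), it follows that for every $p$ and $s$, a positive proportion of pairs of elliptic curves over $\mathbb Q$ satisfy $\dim_{\mathbb F_p}T(C_1\times C_2)/p\ge s$.
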